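\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\cci}{C^\infty_c}
\newcommand{\Q}{\mathcal Q}
\newcommand{\q}{\mathcal Q_\hbar}
\newcommand{\Ot}{\mathcal O_2}
\newcommand{\K}{\mathcal K}
\newcommand{\bs}{\mathbf s}
\newcommand{\bS}{\mathbf S}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title[Quantization of arbitrary Poisson manifolds]
{Strict deformation quantization of arbitrary Poisson manifolds}
\author{Claude}
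\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Poisson manifold $P$ has a strict deformation
quantization over $\R$, with quantization maps that preserve the involution
and are defined on all of $\cci(P)$. Landsman and Ramazan proved existence
for duals of integrable Lie algebroids. Our maps satisfy
$\q(f)\q(g)=\q(fg+\frac{i\hbar}{2}\{f,g\})+O(\hbar^2)$. They may be chosen to
be bijections onto a dense $*$-subalgebra, so that $P$ also has a strict
deformation quantization in Rieffel's original sense. The order of the
expansion is optimal: we construct a Lie algebroid whose dual has no
second-order quantization along any sequence of values of $\hbar$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The observables of a classical system form a Poisson algebra, and the bounded
observables of a quantum system generate a $C^*$-algebra. According to Dirac,
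quantization should turn the Poisson bracket into the commutator divided by
$i\hbar$. Deformation quantization asks for this in the limit $\hbar\to0$.

If $\hbar$ is a formal parameter, as in \cite{BFFLS}, the existence problem
has a complete answer: Kontsevich \cite{Ko} constructed a star product on
every Poisson manifold. In Rieffel's approach \cite{R1}, $\hbar$ is a real
number, the quantum algebras form a continuous field of $C^*$-algebras, and
Dirac's condition holds in norm. Rieffel asked which Poisson manifolds can be
quantized in this way, and noted that the question was open even for the
symplectic two-sphere \cite[Questions 9 and 10]{R3}.

The known constructions are of two kinds. Those of the first kind need some
global structure, such as an action of $\R^d$ that defines the bracket
\cite{R2}, or a prequantum line bundle on a compact K\"ahler manifold
\cite{BMS}. Our starting point is the theorem of Landsman and Ramazan
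\cite{LR}, who quantize the dual $A^*(G)$ of the Lie algebroid of a Lie
groupoid $G$ by means of $C^*(G)$. They also obtain deformed products on the
classical observables, with $C^*$-seminorms in place of norms. They leave open
the case of Lie algebroids that come from no groupoid; these exist by
\cite{AM}.

Constructions of the second kind are local. Natsume, Nest and Peter \cite{NNP}
treat compact symplectic manifolds with $\pi_2=0$ and exact fundamental group.
Li \cite{Li} treats every bivector field, and Clou\^atre and Timko \cite{CT}
have recently given another approach to his theorem in the parallelizable
case. In these results real functions need not go to self-adjoint operators,
and the image of the quantization map need not be an algebra. Thus they
satisfy neither the definition of \cite{LR} nor that of \cite{R1}. Li shows
that for his method both defects are unavoidable unless the bracket is zero.

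In this paper we satisfy both definitions for every Poisson manifold. The
construction draws on three sources.

The first is the idea, going back to Karasev and Maslov \cite{KM} and to
Weinstein, of quantizing $P$ through a symplectic realization $\sigma:S\to P$.
In a Darboux chart of $S$ one may apply Weyl quantization to $f\circ\sigma$.
To do so one must cut this function off, which spoils Dirac's condition near
the edge of the chart. Passing to a complete realization is not an option,
since one exists only when $P$ is integrable \cite{CF2}.

Secondly, one may compress by a projection, as in Berezin--Toeplitz
quantization. If the projection commutes with the observables up to
$O(\hbar)$, their products change only by $O(\hbar^2)$. So we need such a
projection that stays away from the edges of the charts.

Thirdly, Blackadar and Cuntz \cite{BC} showed how to make a projection out of
a \emph{scaling element}, that is, an element $w$ with $(w^*w)w=w$ and
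$w^*w\neq ww^*$. We obtain such an element, modulo $\hbar$, by cutting the
charts into pieces and moving each piece along the fibers of $\sigma$ into the
middle of some chart. The pieces then overlap, but they can be kept orthogonal
with the help of the Cuntz algebra $\Ot$.

This gives the expansion of the product to first order in $\hbar$. One would
like to continue it to a full star product. Fedosov \cite{Fe} found
integrality conditions for this, and Hawkins \cite{Ha} proved that a
second-order quantization of the sphere cannot have a connected set of values
of $\hbar$. The sphere does have a quantization to all orders along a sequence
of values \cite{BMS}. We show that for the dual of a certain nonintegrable Lie
algebroid, second order is impossible along every sequence. (For a different
link between integrability and nonformal quantization see \cite{CaF}.)

The precise statements are Theorems \ref{main1}, \ref{main2} and \ref{main3}
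in section \ref{Sdq}, which also outlines the proofs. Unlike the theorem of
\cite{LR}, they are pure existence results: our fiber algebras do not reflect
the geometry of $P$ as $C^*(G)$ does; see section \ref{Ec}.

\section{Symplectic realizations}\label{Sr}

Throughout, $P$ is a Hausdorff, second countable Poisson manifold without
boundary, of dimension $n\geq1$. The flow $\phi_h^s$ of a real function $h$ is
defined by $\frac{d}{ds}f\circ\phi^s_h=\{f,h\}\circ\phi^s_h$. By a Hamiltonian
diffeomorphism of $\R^{2n}$ we mean the time-one map of a smooth, compactly
supported, time-dependent Hamiltonian.

We use the realization theorem of Karasev and Weinstein in the form of
\cite[Theorem 1]{CM}: some neighbourhood $S$ of the zero section of $T^*P$
carries a symplectic form for which the bundle projection $\sigma:S\to P$ is a
Poisson map. Shrinking $S$, we assume that the fibers of $\sigma$ are
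connected. The next two lemmas are standard; for the first, cf.\ \cite{We}.

\begin{Lemma}\label{homog}
If $\sigma(z)=\sigma(z')$, there is a symplectomorphism $\kappa$ from a
neighbourhood of $z$ to one of $z'$ with $\kappa(z)=z'$ and
$\sigma\circ\kappa=\sigma$.
\end{Lemma}

\begin{proof}
The Hamiltonian vector fields of the functions $f\circ\sigma$ span a
distribution of rank $n$, which is involutive because $\sigma$ is Poisson.
Near $z$ it has independent first integrals $g_1,\dots,g_n$. Since
$\{f\circ\sigma,g_j\}=0$, the Hamiltonian vector fields of the $g_j$ are
tangent to the fibers of $\sigma$, and they span the tangent spaces of these
fibers. Composing their local flows proves the claim for $z'$ close to $z$.
The property in question is thus an equivalence relation with open classes on
a connected fiber.
\end{proof}

\begin{Lemma}\label{extend}
Every germ of a symplectomorphism of $\R^{2n}$ at a point is the germ of a
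Hamiltonian diffeomorphism.
\end{Lemma}

\begin{proof}
A germ $\kappa$ fixing $0$ is joined to its derivative by the path
$t^{-1}\kappa(t\,\cdot)$, and the affine symplectic group is connected. Hence
for any germ $\kappa$ at $z$ there is a smooth path $\kappa_t$ of symplectic
embeddings of a ball $B$ about $z$, from the inclusion to $\kappa$. As
$\kappa_t(B)$ is simply connected, the path is generated by functions $h_t$ on
$\kappa_t(B)$. Multiply $h_t$ by $\rho\circ\kappa_t^{-1}$, where
$\rho\in\cci(B)$ equals $1$ near $z$.
\end{proof}

\begin{Proposition}\label{data}
There is a countable set $\Lambda$, finite if $P$ is compact, with the
following data. For each $\alpha\in\Lambda$ one has sets
$V_\alpha\subset K_\alpha\subset\Omega_\alpha\subset\R^{2n}$, with $K_\alpha$
compact and the other two open, a Poisson map
$\sigma_\alpha:\Omega_\alpha\to P$, and a real function
$\xi_\alpha\in C^\infty(\R^{2n})$. For each $k$ in some set of positive
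integers one has indices $\alpha(k),\beta(k)\in\Lambda$, a real function
$\chi_k\in\cci(\R^{2n})$, and a Hamiltonian diffeomorphism $\kappa_k$.
Moreover:
\begin{enumerate}
\item the sets $\sigma_\alpha(V_\alpha)$ cover $P$, and the
$\sigma_\alpha(\Omega_\alpha)$ form a locally finite family of relatively
compact sets;
\item $\xi_\alpha=0$ on $V_\alpha$, and $\xi_\alpha=1$ outside $K_\alpha$;
\item $\supp\chi_k\subset K_{\alpha(k)}$,
$\kappa_k(\supp\chi_k)\subset V_{\beta(k)}$, and
$\sigma_{\beta(k)}\circ\kappa_k=\sigma_{\alpha(k)}$ on $\supp\chi_k$;
\item the maps $k\mapsto\alpha(k)$ and $k\mapsto\beta(k)$ are finite-to-one,
and
\[
\xi_\alpha^2+\sum_{\alpha(k)=\alpha}\chi_k^2=1 .
\]
\end{enumerate}
\end{Proposition}

\begin{proof}
Take a locally finite cover of $P$ by relatively compact open sets $W_i$, and
compact sets $L_i\subset W_i$ that still cover $P$. Since $\sigma$ is open and
onto, $L_i$ is covered by finitely many sets $\sigma(V)$, where $V$ is open
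and relatively compact in a Darboux chart $\Omega\subset\sigma^{-1}(W_i)$.
These are the $V_\alpha$ and $\Omega_\alpha$, and $\sigma_\alpha$ is $\sigma$
read in the chart. Choose a real $\theta_\alpha\in\cci(\Omega_\alpha)$ equal
to $\pi/2$ on $V_\alpha$, and put $K_\alpha=\supp\theta_\alpha$ and
$\xi_\alpha=\cos\theta_\alpha$.

Every point of $K_\alpha$ lies in the same fiber of $\sigma$ as a point of
some $V_\beta$. By Lemmas \ref{homog} and \ref{extend}, $K_\alpha$ is
therefore covered by finitely many nonempty open sets
$O_k\subset\Omega_\alpha$, each with a Hamiltonian diffeomorphism $\kappa_k$
such that $\kappa_k(O_k)\subset V_{\beta(k)}$ and
$\sigma_{\beta(k)}\circ\kappa_k=\sigma_\alpha$ on $O_k$. Use different labels
$k$ for different $\alpha$, and put $\alpha(k)=\alpha$. Take real
$\rho_k\in\cci(O_k)$ with $\sum_{\alpha(k)=\alpha}\rho_k^2=1$ on $K_\alpha$,
and let $\chi_k=\rho_k\sin\theta_\alpha$. If $\beta(k)=\beta$, then
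$\sigma_{\alpha(k)}(\Omega_{\alpha(k)})$ meets $\sigma_\beta(\Omega_\beta)$.
By (1) this leaves finitely many $k$.
\end{proof}

\section{The Cuntz algebra}\label{Ca}

The Cuntz algebra $\Ot$ is the universal $C^*$-algebra generated by isometries
$t_0,t_1$ with $t_0t_0^*+t_1t_1^*=1$. It is simple, separable and nuclear
\cite{Cu1}. We write $\K$ for the compact operators on a separable
infinite-dimensional Hilbert space. Any two nonzero projections in
$\Ot\otimes\K$ are Murray--von Neumann equivalent \cite{Cu2}. The elements
$s_k=t_1^kt_0$, $k\geq0$, satisfy
\begin{equation}\label{orth}
s_k^*s_l=\delta_{kl}.
\end{equation}

For the deformed products we need a dense subalgebra of the same linear type
as $C^\infty$ of a compact manifold. For a word $\mu=\mu_1\cdots\mu_l$ in the
letters $0,1$, possibly empty, put $|\mu|=l$ and
$t_\mu=t_{\mu_1}\cdots t_{\mu_l}$. The length of a pair $(\mu,\nu)$ is
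$|\mu|+|\nu|$. The pair is \emph{reduced} unless both words end in $0$. Let
$\mathcal B\subset\Ot$ consist of the sums $a=\sum c_{\mu\nu}t_\mu t_\nu^*$
over reduced pairs for which
\[
\|a\|_R=\sum|c_{\mu\nu}|R^{|\mu|+|\nu|}<\infty\quad\text{for all }R\geq1 .
\]
Let $\bs$ be the Fr\'echet space of rapidly decreasing real sequences.

\begin{Lemma}\label{smooth}
The coefficients $c_{\mu\nu}$ are determined by $a$. With the norms
$\|\cdot\|_R$, the space $\mathcal B$ is a Fr\'echet $*$-algebra, continuously
and densely included in $\Ot$. There is a linear homeomorphism
$\mathcal B_{sa}\cong\bs$ taking $1$ to the first unit vector.
\end{Lemma}

\begin{proof}
Let $X$ be the set of eventually zero sequences of $0$'s and $1$'s. Represent
$\Ot$ on $\ell^2(X\times\Z)$ by $t_j\delta_{(x,l)}=\delta_{(jx,l+1)}$. Suppose
that $(\mu,\nu)$ has minimal length among the pairs with $c_{\mu\nu}\neq0$. If
$t_{\mu'}t_{\nu'}^*$ is at least as long and sends
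$\delta_{(\nu00\cdots,|\nu|)}$ to $\delta_{(\mu00\cdots,|\mu|)}$, then
$(\mu',\nu')=(\mu0^r,\nu0^r)$ for some $r\geq0$. For a reduced pair this forces
$r=0$. Hence $c_{\mu\nu}$ is a matrix element of $a$, and $a\neq0$.

The product of two monomials is zero or a monomial whose length $L$ is at most
the sum of the two lengths. By the relation
$t_{\mu0}t_{\nu0}^*=t_\mu t_\nu^*-t_{\mu1}t_{\nu1}^*$, it is a signed sum of at
most $L+1\leq2^L$ reduced monomials of length at most $L$. Thus
$\|ab\|_R\leq\|a\|_{2R}\|b\|_{2R}$, and $\mathcal B$ contains all monomials.
Also $\|a\|\leq\|a\|_1$.

The number of reduced pairs of length at most $L$ lies between $2^L$ and
$8^L$. If they are listed by length, the $j$-th has a length $L_j$ with
$2^{L_j-1}\leq j\leq8^{L_j}$. So the weights $R^{L_j}$ and the powers of $j$
define the same sequence space. Passing to the real and imaginary parts of the
monomials gives the last claim.
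\end{proof}

From now on we put
\begin{equation}\label{defD}
(D,\mathcal D)=
\begin{cases}
(\Ot,\ \mathcal B)&\text{if $P$ is compact},\\
(\Ot\otimes\K,\ \bigcup_mM_m(\mathcal B))&\text{otherwise}.
\end{cases}
\end{equation}
In the second case $\mathcal D$ has the topology of the locally convex direct
sum of its matrix entries.

\section{Strict deformation quantization}\label{Sdq}

A continuous field of $C^*$-algebras over a closed set $I\subseteq\R$ is given
by a $C^*$-algebra $C$ and surjective $*$-homomorphisms
$\varphi_\hbar:C\to A_\hbar$, $\hbar\in I$, with two properties. For $c\in C$,
the function $\hbar\mapsto\|\varphi_\hbar(c)\|$ lies in $C_0(I)$ and has
supremum $\|c\|$. For $u\in C_0(I)$, there is $uc\in C$ with
$\varphi_\hbar(uc)=u(\hbar)\varphi_\hbar(c)$. We assume that $0$ is a
nonisolated point of $I$. The first definition is that of \cite{LR}.

\begin{Definition}\label{defLR}
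A strict deformation quantization of $P$ is a continuous field with
$A_0=C_0(P)$, together with a dense Poisson $*$-subalgebra $A^0\subset C_0(P)$
and a linear map $\Q:A^0\to C$, such that the maps $\q=\varphi_\hbar\circ\Q$
satisfy $\Q_0(f)=f$, $\q(\bar f)=\q(f)^*$, and Dirac's condition
\begin{equation}\label{dirac}
\lim_{\hbar\to0}\|(i\hbar)^{-1}[\q(f),\q(g)]-\q(\{f,g\})\|=0 .
\end{equation}
\end{Definition}

The second is Rieffel's \cite[Definitions 1 and 2]{R3}.

\begin{Definition}\label{defR}
A strict deformation quantization in Rieffel's sense consists of a product
$\times_\hbar$, an involution and a $C^*$-norm $\|\cdot\|_\hbar$ on $A^0$ for
each $\hbar\in I$, equal to those of $C_0(P)$ for $\hbar=0$. The completions
must form a continuous field in which the elements of $A^0$ are continuous
sections, and
$\|(i\hbar)^{-1}(f\times_\hbar g-g\times_\hbar f)-\{f,g\}\|_\hbar\to0$ as
$\hbar\to0$. It is called flabby if $A^0\supseteq\cci(P)$.
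\end{Definition}

The third follows Hawkins \cite{Ha}. We add continuity in the functions, and
ask only for a sequence of values of $\hbar$.

\begin{Definition}\label{def2}
A second-order quantization of $P$ is a family of continuous, linear,
$*$-preserving maps $\q$ from $\cci(P)$ to $C^*$-algebras, indexed by a
sequence of nonzero real numbers $\hbar\to0$, such that
$\|\q(f)\|\to\|f\|_\infty$ and
\begin{equation}\label{second}
\q(f)\q(g)=\q\bigl(fg+\hbar C_1(f,g)+\hbar^2C_2(f,g)\bigr)+o(\hbar^2).
\end{equation}
Here $C_1,C_2$ are separately continuous bilinear operations on $\cci(P)$, and
$C_1(f,g)-C_1(g,f)=i\{f,g\}$.
\end{Definition}

Error terms always refer to the $C^*$-norm, and their constants may depend on
the functions involved. Our results are as follows.

\begin{Theorem}\label{main1}
Every Poisson manifold $P$ has a strict deformation quantization with $I=\R$,
$A^0=\cci(P)$, and $A_\hbar=D$ for $\hbar\neq0$. The maps $\q$ are continuous,
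and for all $f,g\in\cci(P)$
\begin{equation}\label{first}
\q(f)\q(g)=\q\bigl(fg+\tfrac{i\hbar}{2}\{f,g\}\bigr)+O(\hbar^2)
\qquad(\hbar\to0).
\end{equation}
If $P$ is compact, then $\q(1)=1$ for $|\hbar|\leq1$.
\end{Theorem}

\begin{Theorem}\label{main2}
In Theorem \ref{main1} one can arrange that $\q$ is a linear homeomorphism of
$\cci(P)$ onto $\mathcal D$ for every $\hbar\neq0$. Consequently, complex
conjugation together with
\[
f\times_\hbar g=\q^{-1}\bigl(\q(f)\q(g)\bigr),\qquad \|f\|_\hbar=\|\q(f)\|
\]
defines a flabby strict deformation quantization of $P$ in Rieffel's sense,
over $I=\R$, whose products are separately continuous on $\cci(P)$.
\end{Theorem}

\begin{Theorem}\label{main3}
There is a transitive Lie algebroid $E$ of rank $4$ over a $3$-manifold whose
dual $E^*$ has no second-order quantization. In particular, $O(\hbar^2)$ in
Theorem \ref{main1} cannot be replaced by $o(\hbar^2)$, even along a sequence,
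with other fibers, and with a second-order term added.
\end{Theorem}

Section \ref{Wq} applies Weyl quantization in the charts of Proposition
\ref{data}. Section \ref{Ap} constructs the projection by which we compress,
and section \ref{Dc} completes the proof of Theorem \ref{main1}. Theorem
\ref{main2} is deduced in section \ref{Dp} by a perturbation of size
$O(\hbar^2)$. Section \ref{Ob}, which is independent of the others, proves
Theorem \ref{main3}.

\section{Weyl quantization}\label{Wq}

Let $0<\hbar\leq1$. For $a\in\C+\cci(\R^{2n})$, define an operator on
$L^2(\R^n)$ by
\[
\Op(a)\psi(x)=(2\pi\hbar)^{-n}\int e^{i\langle x-y,p\rangle/\hbar}
a\bigl(\tfrac{x+y}{2},p\bigr)\psi(y)\,dy\,dp .
\]
We need the following standard facts; see \cite[Chapters 4 and 13]{Zw} or
\cite{R2}. One has $\Op(1)=1$ and $\Op(\bar a)=\Op(a)^*$. For
$a\in\cci(\R^{2n})$, the operator $\Op(a)$ is compact and norm continuous in
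$\hbar$ and in $a$. Finally,
\begin{gather}
\lim_{\hbar\to0}\|\Op(a)\|=\|a\|_\infty,\label{wnorm}\\
\Op(a)\Op(b)=\Op\bigl(ab+\tfrac{i\hbar}{2}\{a,b\}\bigr)+O(\hbar^2),
\label{moyal}
\end{gather}
where the constant is controlled by the suprema of finitely many derivatives
of $a$ and $b$. The next lemma is Egorov's theorem. Let $\K^+=\K+\C1$.

\begin{Lemma}\label{egorov}
For each Hamiltonian diffeomorphism $\kappa$ there are unitaries $U\in\K^+$,
norm continuous in $\hbar$, with $U^*\Op(a)U=\Op(a\circ\kappa)+O(\hbar)$ for
all $a\in\C+\cci(\R^{2n})$.
\end{Lemma}

\begin{proof}
Let $h_t$ generate an isotopy $\kappa_t$ from the identity to $\kappa$. Solve
$i\hbar\dot U_t=\Op(h_t)U_t$, $U_0=1$, by the Dyson series, and put $U=U_1$.
The functions $a_t=a\circ\kappa\circ\kappa_t^{-1}$ satisfy
$\dot a_t+\{a_t,h_t\}=0$. By (\ref{moyal}), the $t$-derivative of
$U_t^*\Op(a_t)U_t$ is $O(\hbar)$, uniformly in $t$.
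\end{proof}

Fix the data of Proposition \ref{data}. Let $\mathcal R$ be the unital
$*$-algebra of $\Lambda\times\Lambda$ matrices over
$C_b((0,1],\Ot\otimes\K^+)$ with finitely many nonzero entries in each row and
column. The matrix units are called $E_{\beta\alpha}$. We write $\equiv$ for
congruence modulo the ideal $\hbar\mathcal R$, and $\equiv_2$ for congruence
modulo $\hbar^2\mathcal R$. These are conditions on each entry separately. For
matrices with finitely many nonzero entries, they mean equality up to
$O(\hbar)$ and $O(\hbar^2)$ in norm.

A \emph{symbol} is a family $a=(a_\alpha)_{\alpha\in\Lambda}$ in
$\C+\cci(\R^{2n})$. It defines the diagonal matrix $\hat a\in\mathcal R$ with
entries $1\otimes\Op(a_\alpha)$. By (\ref{moyal}),
\begin{equation}\label{symb}
\hat a\hat b\equiv_2\widehat{ab}+\tfrac{i\hbar}{2}\widehat{\{a,b\}} .
\end{equation}
We call $a$ \emph{exterior} if $\supp a_\alpha\cap K_\alpha=\emptyset$ for all
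$\alpha$.

Choose $\zeta_\alpha\in\cci(\Omega_\alpha)$ with $0\leq\zeta_\alpha\leq1$ and
$\zeta_\alpha=1$ near $K_\alpha$. For $f\in\cci(P)$ define a symbol $f^\flat$
and an element $T(f)\in\mathcal R$ by
\[
f^\flat_\alpha=\zeta_\alpha\cdot(f\circ\sigma_\alpha),\qquad
T(f)=\widehat{f^\flat}.
\]
Only finitely many $f^\flat_\alpha$ are nonzero, by local finiteness.

\section{An almost commuting projection}\label{Ap}

Let $U_k$ be the unitaries attached to $\kappa_k$ by Lemma \ref{egorov}, and
put
\begin{equation}\label{defw}
w=\sum_k\bigl(s_k\otimes U_k\Op(\chi_k)\bigr)E_{\beta(k)\alpha(k)} .
\end{equation}
This lies in $\mathcal R$ by Proposition \ref{data}(4). Note that $s_0$ does
not occur in it. Following the recipe of Blackadar and Cuntz \cite{BC} for a
scaling element, we set
\[
v=w+\hat\xi,\qquad e_0=1-vv^*,
\]
and then we correct $e_0$ to
\[
e=3e_0^2-2e_0^3 .
\]

\begin{Proposition}\label{proj}
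The self-adjoint element $e\in\mathcal R$ has the following properties.
\begin{enumerate}
\item $e^2\equiv_2e$.
\item $eT(f)\equiv T(f)e$ for all $f\in\cci(P)$.
\item $e\hat a\equiv\hat ae\equiv0$ for every exterior symbol $a$.
\item $ey\equiv y$ for $y=(s_0\otimes\Op(b))E_{\alpha\alpha}$ with
$b\in\cci(V_\alpha)$.
\end{enumerate}
\end{Proposition}

\begin{proof}
For any symbol $a$, Lemma \ref{egorov} and (\ref{moyal}) give
\begin{align}
\hat aw&\equiv\sum_k\bigl(s_k\otimes
U_k\Op((a_{\beta(k)}\circ\kappa_k)\chi_k)\bigr)E_{\beta(k)\alpha(k)},
\label{aw}\\
w\hat a&\equiv\sum_k\bigl(s_k\otimes
U_k\Op(a_{\alpha(k)}\chi_k)\bigr)E_{\beta(k)\alpha(k)}.\label{wa}
\end{align}

1. The function $\xi_{\beta(k)}$ vanishes on $\kappa_k(\supp\chi_k)$, so
(\ref{aw}) gives $\hat\xi w\equiv0$, and hence $w^*\hat\xi\equiv0$. By
(\ref{orth}) and Proposition \ref{data}(4),
\[
w^*w=\sum_k\bigl(1\otimes\Op(\chi_k)^2\bigr)E_{\alpha(k)\alpha(k)}
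\equiv1-\hat\xi^2 .
\]
Therefore $v^*v\equiv1$, and $e_0^2\equiv e_0$. The identities
\[
e-e_0=(e_0-e_0^2)(2e_0-1),\qquad e-e^2=(e_0-e_0^2)^2(3-2e_0)(1+2e_0)
\]
show that $e\equiv e_0$ and $e^2\equiv_2e$. It now suffices to prove the other
claims for $e_0$.

2. On $\supp\chi_k$, both $f^\flat_{\beta(k)}\circ\kappa_k$ and
$f^\flat_{\alpha(k)}$ equal $f\circ\sigma_{\alpha(k)}$, by Proposition
\ref{data}(3). So (\ref{aw}) and (\ref{wa}) give $T(f)w\equiv wT(f)$. By
(\ref{symb}), $T(f)v\equiv vT(f)$. Taking adjoints and replacing $f$ by
$\bar f$ gives the same for $v^*$.

3. For exterior $a$, the right-hand sides of (\ref{aw}) and (\ref{wa}) vanish.
The same holds for $\bar a$, so $w\hat a\equiv w^*\hat a\equiv0$. Since
$\xi a=a$, we get $v\hat a\equiv v^*\hat a\equiv\hat a$, whence
$e_0\hat a\equiv0$. Take adjoints for the other half.

4. We have $w^*y=0$ by (\ref{orth}), and $\hat\xi y\equiv0$ since
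$\xi_\alpha b=0$. Hence $v^*y\equiv0$.
\end{proof}

\section{Proof of Dirac's condition}\label{Dc}

A family $(\q)_{0<\hbar\leq1}$ of continuous, linear, $*$-preserving maps from
$\cci(P)$ to a fixed $C^*$-algebra will be called \emph{admissible} if each
$\q(f)$ is continuous in $\hbar$, if $\|\q(f)\|\to\|f\|_\infty$ as
$\hbar\to0$, and if (\ref{first}) holds. The last two properties survive when
each $\q(f)$ is changed by $O(\hbar^2)$. Note that (\ref{first}) implies
(\ref{dirac}).

\begin{Proposition}\label{adm}
The formula $\Q(f)=eT(f)e$ defines an admissible family with values in
$\Ot\otimes\K(\ell^2(\Lambda)\otimes L^2(\R^n))$.
\end{Proposition}

\begin{proof}
The entries of $\Q(f)$ take values in the ideal $\Ot\otimes\K$. For $f$
supported in a fixed compact set, they vanish outside a fixed finite block.
The continuity properties and the $*$-property follow.

We prove (\ref{first}). By Proposition \ref{proj}(1) and (2), we have
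$1-e^2\equiv_2(1-e)^2$ and $eT(f)(1-e)\equiv0$. Hence
\begin{equation}\label{compress}
eT(f)T(g)e-\Q(f)\Q(g)\equiv_2\bigl(eT(f)(1-e)\bigr)\bigl((1-e)T(g)e\bigr)
\equiv_20 .
\end{equation}
By (\ref{symb}),
\[
T(f)T(g)\equiv_2T(fg)+\tfrac{i\hbar}{2}T(\{f,g\})+\hat d_0
+\tfrac{i\hbar}{2}\hat d_1,
\]
where $d_0=f^\flat g^\flat-(fg)^\flat$ and
$d_1=\{f^\flat,g^\flat\}-\{f,g\}^\flat$. These symbols are exterior, because
$\zeta_\alpha=1$ near $K_\alpha$ and $\sigma_\alpha$ is a Poisson map. So
$\hbar\,e\hat d_1e\equiv_20$ by Proposition \ref{proj}(3). Choose an exterior
symbol $a$ equal to $1$ near the support of $d_0$. Then
$\hat d_0\equiv_2\hat a\hat d_0$ by (\ref{symb}), and
\[
e\hat d_0e\equiv_2(e\hat a)(\hat d_0e)\equiv_20 .
\]
Together with (\ref{compress}) this gives (\ref{first}).

It remains to find the limit of the norm. Let $F$ be the sum of the
$E_{\alpha\alpha}$ with $f^\flat_\alpha\neq0$. Then
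$\|eF\|^2=\|Fe^2F\|\leq\|eF\|+O(\hbar^2)$, so $\limsup\|eF\|\leq1$. Since
$\Q(f)=(eF)T(f)(eF)^*$, (\ref{wnorm}) gives
$\limsup\|\q(f)\|\leq\|f\|_\infty$.

Conversely, write a given point of $P$ as $\sigma_\alpha(z)$ with
$z\in V_\alpha$. Take $b\in\cci(V_\alpha)$ with $0\leq b\leq1$ and $b(z)=1$,
and let $y$ be as in Proposition \ref{proj}(4). Then $\|y\|\to1$, and
\[
y^*\Q(f)y\equiv y^*T(f)y\equiv
\bigl(1\otimes\Op(b^2f^\flat_\alpha)\bigr)E_{\alpha\alpha}.
\]
By (\ref{wnorm}), $\liminf\|\q(f)\|\geq|f(\sigma_\alpha(z))|$.
\end{proof}

\begin{Lemma}\label{unital}
If $P$ is compact, there is an admissible family with values in $\Ot$ and with
$\q(1)=1$.
\end{Lemma}

\begin{proof}
Start from Proposition \ref{adm}. We have $\q(1)^2=\q(1)+O(\hbar^2)$ and
$\|\q(1)\|\to1$. So on some interval $0<\hbar\leq\hbar_0$, the spectral
projection $p_\hbar$ of $\q(1)$ for $(\frac12,\infty)$ is a nonzero element of
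$\Ot\otimes\K$, continuous in $\hbar$, with $p_\hbar=\q(1)+O(\hbar^2)$. Fix
$x_0\in P$. By (\ref{first}), the map
\[
f\mapsto p_\hbar\q(f-f(x_0))p_\hbar+f(x_0)p_\hbar
\]
differs from $\q$ by $O(\hbar^2)$ on each $f$, and it sends $1$ to $p_\hbar$.

A continuous path of projections is implemented by a continuous path of
unitaries, and $p_{\hbar_0}$ is equivalent to $1\otimes p$ with $p\in\K$ of
rank one. Hence there are partial isometries $u_\hbar$, continuous in $\hbar$,
with $u_\hbar u_\hbar^*=p_\hbar$ and $u_\hbar^*u_\hbar=1\otimes p$.
Conjugating by them gives unital maps into $\Ot\otimes p\cong\Ot$. Keep the
family constant for $\hbar\geq\hbar_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Take an admissible family with values in $D$, unital if $P$ is compact, and
put $\q=\hbar^{-1}\Q_1$ for $\hbar>1$. For $\hbar<0$, use the map with
parameter $|\hbar|$ obtained in the same way from the opposite bracket. Then
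(\ref{first}) holds for both signs of $\hbar$.

Write $\R^*=\R\setminus\{0\}$. Let $C$ be the closure of
$\Q(\cci(P))+C_0(\R^*,D)$ in $C_b(\R^*,D)$. It is a $C^*$-algebra, since
$\Q(f)\Q(g)-\Q(fg)\in C_0(\R^*,D)$. For $\hbar\neq0$, let $\varphi_\hbar$ be
evaluation at $\hbar$; this maps onto $D$.

For $c\in\Q(f)+C_0(\R^*,D)$ we have
$\lim_{\hbar\to0}\|c(\hbar)\|=\|f\|_\infty$. Thus $\varphi_0(c)=f$ is well
defined and contractive. It extends to a $*$-homomorphism $C\to C_0(P)$ with
dense image, which is therefore onto. The identity
$\lim_{\hbar\to0}\|c(\hbar)\|=\|\varphi_0(c)\|$ and the vanishing of $c$ at
infinity pass to uniform limits. Finally,
$u\Q(f)\in u(0)\Q(f)+C_0(\R^*,D)$ for $u\in C_0(\R)$. So we have a continuous
field, and all conditions of Definition \ref{defLR} hold.
\end{proof}

\section{Deformed products}\label{Dp}

Put $\bS=\bs$ if $P$ is compact. Otherwise let $\bS=\bs^{(\N)}$ be the locally
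convex direct sum of countably many copies of $\bs$. By Lemma \ref{smooth},
$\mathcal D_{sa}\cong\bS$. The analogous statement for test functions is well
known (cf.\ \cite{Va}); we recall a proof.

\begin{Lemma}\label{seq}
There is a linear homeomorphism $\cci(P,\R)\cong\bS$. If $P$ is compact, it
may be chosen to take $1$ to the first unit vector.
\end{Lemma}

\begin{proof}
For compact $P$, expand in the real eigenfunctions of a Laplacian, starting
with the constant one, and use elliptic regularity and Weyl's law.

Otherwise we use Pe\l czy\'nski's decomposition method. Put $X=\cci(P,\R)$,
and regard $\bS$ as a direct sum of copies of $C^\infty(\mathbb T^n,\R)$. Take
a locally finite partition $\sum\rho_i^2=1$, with each $\rho_i$ compactly
supported in a chart that is embedded in $\mathbb T^n$. The map
$f\mapsto(\rho_if)$ has the left inverse $(g_i)\mapsto\sum\rho_ig_i$, so
$\bS\cong X\oplus X'$ for some $X'$.

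Next take $\rho\in\cci(\R^n,\R)$ with $\sum_{l\in\Z^n}\rho(\cdot+l)^2=1$.
Multiplication of periodic functions by $\rho$ has the left inverse
$f\mapsto\sum_l(\rho f)(\cdot+l)$. Applying this in an infinite, locally
finite family of disjoint charts gives $X\cong\bS\oplus X''$. Since
$\bS\cong\bS^{(\N)}\cong X^{(\N)}\oplus X'^{(\N)}$, we conclude that
$\bS\cong\bS\oplus X\cong\bS\oplus\bS\oplus X''\cong X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $(\q)$ be an admissible family with values in $D$, unital if $P$ is
compact. We construct linear homeomorphisms
$\Phi_\hbar:\cci(P,\R)\to\mathcal D_{sa}$, unital in the compact case, such
that $\Phi_\hbar(f)$ is continuous in $\hbar$ and equals $\q(f)+O(\hbar^2)$.
Their complexifications form an admissible family, which can be used in the
proof of Theorem \ref{main1}. As $\mathcal D$ is a dense $*$-subalgebra of $D$
with separately continuous product, the theorem follows.

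Identify both $\cci(P,\R)$ and $\mathcal D_{sa}$ with $\bS$, and list the unit
vectors of $\bS$ as $\delta_1,\delta_2,\dots$. In the compact case
$\delta_1=1$ on both sides. Call a sequence $\gamma_j\geq1$ a weight if
$|u|_\gamma=\sum\gamma_j|u_j|$ is a continuous norm on $\bS$. These norms
define the topology. For every weight $\gamma$ there is a weight $\gamma'$
with $\gamma'_j/\gamma_j\to\infty$: multiply by $il$ at the $l$-th coordinate
of the $i$-th copy of $\bs$.

We first approximate $\q$ by finite matrices. By the Banach--Steinhaus
theorem, there is a weight $\gamma$ such that $\|\q(u)\|\leq|u|_\gamma$ for all
$\hbar$, and also $\|u\|_D\leq|u|_\gamma$. Choose $\gamma'$ as above. For a
continuous linear map $L:\bS\to D$ put
\[
\tn{L}=\sup_j\|L\delta_j\|/\gamma'_j,\quad\text{so that}\quad
\|Lu\|\leq\tn{L}\,|u|_{\gamma'} .
\]
Since $\|\q\delta_j\|/\gamma'_j\to0$ uniformly in $\hbar$, the map
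$\hbar\mapsto\q$ is continuous for $\tn{\cdot}$. Since the $\delta_j$ span a
dense subspace of $D_{sa}$, each $\q$ is a $\tn{\cdot}$-limit of real matrices
with finitely many nonzero entries. A locally finite partition of unity on
$(0,1]$ now gives a continuous family of such matrices $a_\hbar$, of locally
bounded size, with
\[
\tn{\q-a_\hbar}\leq\hbar^2 .
\]
In the compact case we can take $a_\hbar\delta_1=\delta_1$.

We now make $a_\hbar$ invertible. Let $\Pi$ be the projection that deletes the
first coordinate if $P$ is compact, and the identity otherwise. Put
$\bS'=\Pi\bS$ and $a'_\hbar=\Pi a_\hbar|_{\bS'}$. Choose an increasing
sequence of finite-dimensional coordinate subspaces $F_m\subset\bS'$ such
that, for $\hbar\geq1/(m+1)$, the matrix $a'_\hbar$ has its image in $F_m$ and
vanishes on the unit vectors outside $F_m$.

Let $G_m$ be the set of rotations $R$ of finitely many coordinates of $\bS'$
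with $RF_m\perp F_m$. Then $G_{m+1}\subset G_m$. With $d=\dim F_m$ and $N$
large, $G_m\cap SO(N)$ is a bundle with fiber $SO(N-d)$ over the Stiefel
manifold of orthonormal $d$-frames in $\R^{N-d}$. So it is nonempty and
connected. Choose $R_{1/m}\in G_m$, and join $R_{1/m}$ to $R_{1/(m+1)}$ by a
path $R_\hbar$ in some $G_m\cap SO(N)$. Then $a'_\hbar R_\hbar a'_\hbar=0$ for
all $0<\hbar\leq1$. Define
\[
\Phi_\hbar=a_\hbar+\epsilon_\hbar R_\hbar^{-1}\Pi,\qquad
\epsilon_\hbar=\hbar^2/\tn{R_\hbar^{-1}\Pi}.
\]
The number $\epsilon_\hbar$ is positive and continuous in $\hbar$, and
$\tn{\Phi_\hbar-\q}\leq2\hbar^2$. Moreover,
\[
\Pi\Phi_\hbar|_{\bS'}=R_\hbar^{-1}(\epsilon_\hbar+R_\hbar a'_\hbar)
\]
is a linear homeomorphism of $\bS'$, because $(R_\hbar a'_\hbar)^2=0$. In the
compact case we also have $\Phi_\hbar\delta_1=\delta_1$. Hence $\Phi_\hbar$ is
a linear homeomorphism of $\bS$ in both cases.
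\end{proof}

\section{An obstruction at second order}\label{Ob}

We now prove Theorem \ref{main3}. The Poisson manifold has a local Casimir
function $c$. A sphere forces the local spectrum of $\q(c)/\hbar$ into a coset
of $\Z$, in the spirit of \cite{Ha}. Going around a loop halves $c$. We show
that these two facts are incompatible.

Let $S^2_+$ be the open northern hemisphere, with coordinates $y=(y_1,y_2)$
given by projection to the unit disc. The base of $E$ is the open subset
\[
M=M_1\cup M_2,\qquad M_1=S^2\times(-1,1),\qquad M_2=S^2_+\times\R/4\Z
\]
of $S^2\times\R/4\Z$. The second coordinate is called $q$.

Let $E_1$ be the Atiyah algebroid of the principal $SO(2)$-bundle
$SO(3)\times(-1,1)\to M_1$, so that $E_1^*=T^*(SO(3)\times(-1,1))/SO(2)$.
Trivialize this bundle over $S^2_+$ by the shortest rotation taking the north
pole to $y$. Over $M_1\cap M_2$ this identifies $E_1$ with
$T(M_1\cap M_2)\times\R$. The dual has coordinates $(y,q,\eta,p,c)$, where
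$\eta,p$ are the momenta conjugate to $y,q$, and $c$ is a Casimir function.

Let $E_2$ be the quotient of $T(S^2_+\times\R)\times\R$ by the Lie algebroid
automorphism that acts on the dual as
\[
(y,q,\eta,p,c)\mapsto(y,q+4,\eta,p,2c).
\]
This is a Lie algebroid over $M_2$ that agrees with $E_1$ over $M_1\cap M_2$.
Gluing gives $E$, and we take $P=E^*$.

The left action of $SO(3)$ on $E_1^*$ has an equivariant moment map
$(J_1,J_2,J_3)$, where $J_i$ generates the rotations about the $i$-th axis. In
our trivialization a rotation about the third axis turns both $y$ and the
fiber coordinate by the same angle. Hence
\[
J_3=y_1\eta_2-y_2\eta_1+c .
\]
Let $B$ be the set where $|y|,|q|,|\eta|,|p|,|c|<\frac12$, with origin $x_0$,
and let $B_0=B\cap\{c=0\}$. The flow of $J_3$ preserves $B$. Fix an
$SO(3)$-invariant, relatively compact open set $O\subset E_1^*$ containing
$B$.

We replace $J_1,J_3,c,p$ by real functions in $\cci(P)$, with the same names.
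The first two are unchanged on $O$, the third on $B$, and the last near its
trajectories that start in $\bar B$ and run for times in $[0,4]$. Then
$\phi=\phi_p^4$ acts on $B$ by halving $c$. So it fixes $B_0$ pointwise, and
\begin{equation}\label{halve}
c\circ\phi=c/2,\qquad J_3\circ\phi=J_3-c/2\qquad\text{on }B.
\end{equation}

Suppose that $P$ has a second-order quantization, and drop the subscript of
$\q$. Multiplication by $-1$ in the fibers of $E^*$ reverses the bracket, so
after passing to a subsequence we may assume $\hbar>0$. By the
Banach--Steinhaus theorem the maps $\Q$ are equicontinuous, and the error in
(\ref{second}) is uniform when one argument is fixed and the other runs
through a compact subset of $\cci(P)$. For real $h$ put
$U_h^s=\exp(-is\Q(h)/\hbar)$.

\begin{Lemma}\label{eg2}
For $f\in\cci(P)$ and real $h\in\cci(P)$ there is a continuous path
$s\mapsto f_s$ in $\cci(P)$, real if $f$ is real, such that locally uniformly
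in $s$
\begin{equation}\label{egeq}
U_h^{-s}\Q(f)U_h^s=\Q(f\circ\phi_h^s+\hbar f_s)+o(\hbar).
\end{equation}
\end{Lemma}

\begin{proof}
Put $F_r=f\circ\phi_h^{s-r}$ and $g_{r,s}=i(C_2(h,F_r)-C_2(F_r,h))$. By
(\ref{second}),
\[
\frac{d}{dr}\,U_h^{-r}\Q(F_r)U_h^r=\hbar\,U_h^{-r}\Q(g_{r,s})U_h^r+o(\hbar).
\]
Integration gives $U_h^{-s}\Q(f)U_h^s=\Q(f\circ\phi_h^s)+O(\hbar)$, uniformly
for $(s,f)$ in compact sets. Insert this in the right-hand side and integrate
again. The result is (\ref{egeq}) with $f_s=\int_0^sg_{r,s}\circ\phi_h^r\,dr$.
For real $f$, take self-adjoint parts.
\end{proof}

Exponentiating (\ref{egeq}) we find, for real $f$ and fixed $r,s$,
\begin{equation}\label{conj}
U_h^{-s}U_f^rU_h^s=U^r_{f\circ\phi_h^s+\hbar f_s}+o(1).
\end{equation}

Represent the $C^*$-algebras faithfully on Hilbert spaces, and fix a free
ultrafilter on the sequence of values of $\hbar$. From now on, limits and the
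words ``almost all'' refer to this ultrafilter. Let $H$ be the ultraproduct
Hilbert space, that is, the space of bounded sequences of vectors modulo those
tending to zero. A bounded sequence of operators acts on $H$, and its norm
there is the limit of the norms. For $x\in P$ put
\[
H_x=\{\psi\in H\mid\Q(f)\psi=f(x)\psi\text{ for all }f\in\cci(P)\}.
\]
By (\ref{egeq}), $U_h^s$ maps $H_x$ onto $H_{\phi_h^s(x)}$.

We shall use the following observation. Suppose that $C_0(Y)$, with $Y$ a
manifold, is represented on $H$ by bounded sequences of operators. Then every
point of the support of the representation has a joint eigenvector. Indeed,
take $F\in C_0(Y)$ with $0\leq F\leq1$ that equals $1$ only at this point. It
is represented by positive operators whose norms tend to $1$. A sequence of
unit vectors on which these norms are asymptotically attained defines $\psi$
with $F\psi=\psi$, and the spectral measure of $\psi$ sits at the given point.
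In particular, $H_x\neq0$ for all $x$.

For unitaries on $H$, write $U\sim_xU'$ if $U\psi=zU'\psi$ for some scalar $z$
and all $\psi\in H_x$.

\begin{Lemma}\label{local}
Let $f,g,a,k\in\cci(P)$ be real. Let $N$ be an open set on which $f=g+a$ and
on which the Hamiltonian vector field of $a$ vanishes. If
$x_r=\phi_g^r(x)\in N$ for $0\leq r\leq s$, then
$U^s_{f+\hbar k}\sim_xU_a^sU_g^s$.
\end{Lemma}

\begin{proof}
Take $\rho\in\cci(N)$ equal to $1$ at all the $x_r$. Let $\psi$ represent an
element of $H_x$, and put $\psi_r=U_a^rU_g^r\psi$. The flow of $a$ fixes $N$
pointwise. So by (\ref{egeq}),
\[
i\hbar\dot\psi_r=\Q(G_r+\hbar g_{-r})\psi_r+o(\hbar),
\]
where $G_r=a+g\circ\phi_a^{-r}$ equals $f$ on $N$. Put
$u_r=U^{-r}_{f+\hbar k}\Q(\rho)\psi_r$. Since $f\rho=\rho G_r$, (\ref{second})
gives $\dot u_r=U^{-r}_{f+\hbar k}\Q(m_r)\psi_r+o(1)$, with
\[
m_r=i\bigl(C_1(f,\rho)+k\rho-C_1(\rho,G_r)-\rho g_{-r}\bigr).
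\]
By Lemma \ref{eg2} and equicontinuity, $\Q(m_r)\psi_r=m_r(x_r)\psi_r+o(1)$ and
$\Q(\rho)\psi_r=\psi_r+o(1)$, uniformly in $r$. Thus
$\dot u_r=m_r(x_r)u_r+o(1)$, and in $H$ we obtain
\[
U^{-s}_{f+\hbar k}U_a^sU_g^s\psi=\exp\Bigl(\int_0^sm_r(x_r)\,dr\Bigr)\psi .
\qedhere
\]
\end{proof}

Put $L=\Q(c)/\hbar$.

\begin{Lemma}\label{integral}
For $x\in B_0$, the operator $e^{2\pi iL}$ acts on $H_x$ as a scalar.
\end{Lemma}

\begin{proof}
Let $Z=U_{J_3}^{2\pi}$ and $R=U_{J_1}^{\pi}$. On $O$ we have
$J_3\circ\phi_{J_1}^\pi=-J_3$ and $J_1\circ\phi_{J_3}^{2\pi}=J_1$. By
(\ref{conj}) and Lemma \ref{local} with $N=O$ and $a=0$,
\[
R^*ZR\sim_xZ^*,\qquad Z^*RZ\sim_xR .
\]
Hence $RZ\sim_xZR\sim_xRZ^*$, so that $Z^2\sim_x1$.

The unitary $W=U_p^4$ maps $H_x$ onto itself, so $W^*Z^2W\sim_x1$ as well. On
the other hand, (\ref{conj}), (\ref{halve}) and Lemma \ref{local} with $N=B$,
$g=J_3$, $a=-c/2$ give $W^*Z^2W\sim_xe^{2\pi iL}Z^2$.
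\end{proof}

Let $x\in B$ and let $\lambda=(\lambda_\hbar)$ be a real sequence, possibly
unbounded. We call $(x,\lambda)$ \emph{spectral} if there is a bounded sequence
$\psi$, representing a nonzero element of $H_x$, with
$\|(L-\lambda)\psi\|\to0$.

\begin{Lemma}\label{transport}
Suppose that $\kappa=\phi_h^s$ maps $B$ into $B$ and that
$c\circ\kappa=\theta c$ on $B$ for a real constant $\theta$. Let $K\subset B$
be compact. There is a continuous function $b:K\to\R$ such that
$(\kappa(x),\theta\lambda+b(x))$ is spectral whenever $x\in K$ and
$(x,\lambda)$ is spectral.
\end{Lemma}

\begin{proof}
Take $\rho\in\cci(B)$ equal to $1$ on $K$, and put $U=U_h^s$. By (\ref{egeq})
and (\ref{second}),
\[
U^*LU\Q(\rho)=\theta\Q(\rho)L+\Q(b)+o(1),
\]
where $b=C_1(c\circ\kappa,\rho)+c_s\rho-\theta C_1(\rho,c)$. Let $\psi$ be a
sequence for $(x,\lambda)$. Then $\psi'=U\Q(\rho)\psi$ represents a nonzero
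element of $H_{\kappa(x)}$, and $(L-\theta\lambda-b(x))\psi'\to0$. As $L$ is
self-adjoint, $b(x)$ is real in this situation. So we may replace $b$ by its
real part.
\end{proof}

Now fix $\rho\in\cci(B)$ with $0\leq\rho\leq1$ and $\rho=1$ near $x_0$, and
put $K=\supp\rho$ and $A=\Q(\rho)$. Let $\Pi_m$ be the spectral projection of
$L$ for $[m,m+1)$, and define
\[
\Sigma_\hbar=\{m\in\Z\mid\|\Pi_mA\|\geq\tfrac14\}.
\]

\begin{Lemma}\label{sigma}
\begin{enumerate}
\item If $(x_0,\lambda)$ is spectral, then for almost all $\hbar$ some element
of $\Sigma_\hbar$ lies within distance $2$ of $\lambda_\hbar$.
\item If $m_\hbar\in\Sigma_\hbar$ for almost all $\hbar$, then $(x,m+r)$ is
spectral for some $x\in K$ and some constant $r\in[-1,2]$. Moreover,
$c(x)=\lim\hbar m_\hbar$.
\item For each small $\delta>0$ and almost all $\hbar$, there is
$m\in\Sigma_\hbar$ with $\delta/2\leq\hbar m\leq2\delta$.
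\end{enumerate}
\end{Lemma}

\begin{proof}
1. Let $m$ be an integer nearest to $\lambda$, and let $\psi$ be a sequence
for $(x_0,\lambda)$. Then $(\Pi_{m-1}+\Pi_m)A\psi=\psi$ in $H$. So for almost
all $\hbar$, either $m-1$ or $m$ lies in $\Sigma_\hbar$.

2. For $f\in\cci(B)$ we have $\{c,f\}=0$, so $\|[L,\Q(f)]\|\to0$ by
(\ref{second}). The resolvents of $L-m$ therefore commute with $\Q(f)$ on $H$.
Thus $u\otimes f\mapsto u(L-m)\Q(f)$ defines a representation of
$C_0(\R\times B)$ on $H$. It does not kill $u\otimes\rho$ when $u=1$ on
$[0,1]$, so its support contains a point $(r,x)\in[-1,2]\times K$.

A joint eigenvector $\psi$ at this point lies in $H_x$ and satisfies
$u(L-m)\psi=u(r)\psi$ for all $u\in C_0(\R)$. Take $u\in C_c(\R)$ with
$u(r)=1$. The sequence $\psi'=u(L-m)\psi$ represents the same vector, and
$(L-m-r)\psi'\to0$ because $(t-r)u(t)$ vanishes at $t=r$. Multiplying by
$\hbar$ gives $c(x)=\lim\hbar m$.

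3. Take a Schwartz function $F$ of integral $1$ whose Fourier transform is
supported in $(-1,1)$, and put $A'=\int F(t)e^{itL}Ae^{-itL}dt$. Then
$\|A-A'\|\leq\|[L,A]\|\int|tF(t)|\,dt\to0$, and $\Pi_mA'\Pi_l=0$ for
$|m-l|\geq2$. Let $\Pi$ be the sum of the $\Pi_m$ with
$\delta/2\leq\hbar m\leq2\delta$. Splitting $\Pi A'$ into its three block
diagonals gives
\[
\|\Pi A\|\leq3\max_m\|\Pi_mA\|+o(1),
\]
with the maximum over the same range. For small $\delta$ there is $x\in B$
with $\rho(x)=1$ and $c(x)=\delta$. Then $\Pi A\psi=\psi$ for $\psi\in H_x$,
so the limit of the maximum is at least $\frac13$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
Let $b$ be the function of Lemma \ref{transport} for $\kappa=\phi$ and
$\theta=\frac12$. Suppose that $x\in K\cap B_0$ and that $(x,\lambda)$ is
spectral with $\lambda$ constant. Since $\phi(x)=x$, iteration shows that
\[
\bigl(x,\ 2b(x)+2^{-j}(\lambda-2b(x))\bigr)
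\]
is spectral for every $j\geq0$. By Lemma \ref{integral}, all these numbers are
congruent modulo $\Z$. Hence
\begin{equation}\label{fixed}
\lambda=2b(x).
\end{equation}

Fix an integer $m_0>1+2\max_K|b|$, and let $m_\hbar$ be the least element of
$\Sigma_\hbar$ that is at least $m_0$. By Lemma \ref{sigma}(3), it exists for
almost all $\hbar$, and $\hbar m_\hbar\to0$. By Lemma \ref{sigma}(2), some
pair $(x,m+r)$ with $x\in K\cap B_0$ and $r\geq-1$ is spectral. If $m$ were
constant for almost all $\hbar$, this would contradict (\ref{fixed}).
Therefore $m_\hbar\to\infty$.

Cutting off a linear function of $(y,q,\eta,p)$, we find $h\in\cci(B)$ whose
time-one map takes $x$ to $x_0$. This map preserves $B$ and $c$. Apply Lemma
\ref{transport} first to it and then to $\phi$. It follows that
$(x_0,m/2+r')$ is spectral for some constant $r'$. By Lemma \ref{sigma}(1),
for almost all $\hbar$ the set $\Sigma_\hbar$ has an element within distance
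$2$ of $m_\hbar/2+r'$. As $m_\hbar\to\infty$, this element lies in
$[m_0,m_\hbar)$ for almost all $\hbar$. This contradicts the choice of
$m_\hbar$.
\end{proof}

\section{Examples and comments}\label{Ec}

\begin{Example}
Duals of Lie algebroids
\end{Example}

Theorems \ref{main1} and \ref{main2} apply to the dual of every Lie algebroid.
This settles the existence question raised at the end of \cite{LR}, without
constructing a $C^*$-algebra for local Lie groupoids. Already in the
integrable case, Theorem \ref{main2} gives norms where the semi-strict
quantization of \cite{LR} gives seminorms. The algebroid of section \ref{Ob}
is not integrable: its monodromy group is nonzero and stable under halving,
hence not discrete \cite{CF1}.

\begin{Example}
Symplectic manifolds
\end{Example}

No integrality or topological condition is needed. In particular, the sphere,
and a product of two spheres of incommensurable areas, have flabby strict
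deformation quantizations in Rieffel's sense over $\R$. For the sphere the
products cannot be $SO(3)$-invariant \cite{R1}, and the quantization cannot be
of second order on an interval \cite{Ha}.

\begin{Example}
A Poisson manifold whose quantizations have no traces
\end{Example}

Algebras without traces, such as $\Ot$, cannot be avoided in general. Let
$P=\Gamma\backslash SL_2(\R)$ with $\Gamma$ a cocompact lattice. Take
left-invariant vector fields $X$ and $Y\neq0$ with $[X,Y]=Y$, and the Poisson
tensor $X\wedge Y$. A left-invariant $1$-form $\vartheta$ with
$\vartheta(Y)=-1$ satisfies $d\vartheta(X,Y)=1$. Writing
$\vartheta=\sum f_j\,dg_j$ as a finite sum, we get $\sum\{f_j,g_j\}=1$. In any
unital quantization of $C^\infty(P)$, Dirac's condition gives
$\|(i\hbar)^{-1}\sum[\q(f_j),\q(g_j)]-1\|\to0$. So $A_\hbar$ has no tracial
state for small $\hbar\neq0$.

\begin{remark}
Li's construction does not use the Jacobi identity, a point criticized in
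\cite{Ha}. By contrast, \emph{the bracket of a bivector field has an
admissible family if and only if it is Poisson}. To see necessity, write
$[\q(g),\q(h)]=i\hbar\q(\{g,h\})+\hbar^2\Delta(g,h)$ with $\Delta(g,h)$
bounded. Insert this in the Jacobi identity for commutators and divide by
$\hbar^2$. With sums over cyclic permutations,
\[
\q\Bigl(\sum\{f,\{g,h\}\}\Bigr)=\sum[\q(f),\Delta(g,h)]+O(\hbar).
\]
Now $\Q$ embeds $C_0(P)$ in the $C^*$-algebra of bounded families modulo those
that tend to zero. A state of this algebra that extends evaluation at a point
has $\Q(f)$ in its multiplicative domain, and so it kills the right-hand side.
\end{remark}

\begin{remark}
There is also a positive quantization. In the definition of $T(f)$, replace
$\Op(a)$ by the anti-Wick operator $\Op(e^{\hbar\nabla^2/4}a)$. This is
positive for $a\geq0$ and equals $\Op(a+\frac\hbar4\nabla^2a)+O(\hbar^2)$. Then
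$eT(f)e$ becomes a positive map
\[
\Q^+(f)=\Q(f)+\hbar\,e\hat be+O(\hbar^2),\qquad b=\tfrac14\nabla^2f^\flat,
\]
with $\Q$ as in Proposition \ref{adm}. By Proposition \ref{proj} and
(\ref{symb}), $e\hat be$ commutes with every $\Q(g)$ up to $O(\hbar)$. Hence
$\Q^+$ satisfies (\ref{dirac}) with error $O(\hbar)$, and it defines a strict
deformation quantization with fibers $\Ot\otimes\K$.
\end{remark}

\begin{remark}
These results answer several questions in \cite{R3}. There is no obstruction
to strict deformation quantization, flabby or not (Questions 9, 10 and 24).
Positive strict quantizations always exist, and so do faithful ones that
preserve the involution (Questions 27 and 28). The $K$-groups in a flabby
strict deformation quantization need not be constant (Question 18), since
$K_0(\Ot)=0$ while $K^0(P)\neq0$ for compact $P$.

The last point also shows the limits of the method. The construction depends
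on many choices, and the fibers retain nothing of the $K$-theory or the
symplectic leaves of $P$. The products $\times_\hbar$ are shown to approach the
pointwise product only in the norms $\|\cdot\|_\hbar$, as Definition
\ref{defR} requires. For integrable algebroids, and for the index theory
discussed in \cite{LR}, the groupoid quantization remains the natural one. We
do not address leaf-preserving quantizations \cite[Question 12]{R3}.
\end{remark}

\end{document}
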